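\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{note}[theorem]{Note}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\R}{\mathbf{R}}
\renewcommand{\S}{\mathbf{S}}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\II}{\mathrm{II}}

\begin{document}

\title[Total Gauss-Bonnet curvatures]{Total Gauss-Bonnet curvatures of manifolds\\ with curvature bounded below}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the $L^1$ norms of all Gauss-Bonnet curvatures of a closed manifold with bounded diameter and sectional curvature bounded below, provided that its balls of a fixed radius have more than half the volume of model balls. If the lower bound holds for the curvature operator, then no volume assumption is needed. This proves the Alesker-Petrunin conjecture on intrinsic volumes for these two classes of manifolds, in every dimension.
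\end{abstract}

\maketitle

\section{Introduction}
The \emph{Gauss-Bonnet curvature} $L_k$ of a Riemannian manifold $M^n$, for $0\leq 2k\leq n$, is a constant multiple of the average of the Pfaffian of the curvature tensor over all tangent $2k$-planes. Up to constants, $L_1$ is the scalar curvature, and $L_{n/2}$ is the Chern-Gauss-Bonnet integrand. When $M$ is closed, the integrals $\int_M L_k$, suitably normalized, are the \emph{intrinsic volumes} $V_{n-2k}(M)$ of Weyl \cite{weyl}. All other intrinsic volumes vanish. Let $K$ denote the sectional curvature of $M$, $|B_r(p)|$ be the volume of the ball of radius $r$ about $p$, and $v(r)$ be the corresponding volume in hyperbolic $n$-space. We prove

\begin{theorem}\label{thm:main}
Let $M^n$ be a closed connected Riemannian manifold with $K\geq-1$ and diameter at most $D$. Suppose that there are $r,\epsilon>0$ such that
\be\label{eq:half}
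|B_r(p)|\geq\left(\tfrac12+\epsilon\right)v(r)
\ee
for all $p\in M$. Then $\int_M|L_k|\leq C(n,D,r,\epsilon)$ for every $k$.
\end{theorem}

Under a stronger curvature condition, arbitrary collapse is allowed:

\begin{theorem}\label{thm:op}
Let $M^n$ be a closed connected Riemannian manifold with curvature operator $\geq-1$ and diameter at most $D$. Then $\int_M|L_k|\leq C(n,D)$ for every $k$.
\end{theorem}

The first theorem follows from a local estimate, which also controls the smallest sectional curvature $K_{\min}(x)$ at points $x\in M$. With $B^n$ denoting the unit ball of $\R^n$, that estimate yields

\begin{corollary}\label{cor:open}
Let $M^n$ be complete, with $K\geq0$ and $|B_r(p)|\geq(\frac12+\epsilon)|B^n|r^n$ for some $p\in M$ and all $r>0$. Then
\[
\int_{B_r(p)}|L_k|\leq C(n,\epsilon)\,r^{n-2k},\qquad\text{and}\qquad\int_M K_{\min}^{n/2}\leq C(n,\epsilon).
\]
In particular, for even $n$ the Chern-Gauss-Bonnet integrand is absolutely integrable.
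\end{corollary}

The \emph{Alesker-Petrunin conjecture} \cite[Sec. 3]{alesker} asserts that the intrinsic volumes of a closed connected manifold are bounded in terms of its dimension, its diameter, and a lower bound for $K$. It holds for $V_n$ by Bishop's inequality, for $V_0=\chi$ by Gromov's bound on Betti numbers \cite{gromov}, and for $V_{n-2}$ by a theorem of Petrunin \cite{petrunin}. Theorems \ref{thm:main} and \ref{thm:op} establish it for all intrinsic volumes, with absolute values inside the integrals, under their respective hypotheses. We do not prove the conjecture in full, since we cannot remove \eqref{eq:half} when only $K$ is bounded below; see Note \ref{note:half}. Condition \eqref{eq:half} does allow limit spaces with singular strata of any codimension $\geq 2$, including edges of any cone angle greater than $\pi$.

Earlier estimates of this type mostly concern the scalar curvature. Lebedeva and Petrunin \cite{lebedeva-petrunin} showed that its integral is continuous under noncollapsed convergence, Li \cite{li} extended Petrunin's bound to spaces with singularities, and Fujioka \cite{fujioka} found an analogue for upper curvature bounds. Sharp bounds were obtained by Xu \cite{xu} in dimensions $n\leq6$, and by Ge, Li and Li \cite{ge-li-li} for curvature operator $\geq1$. The argument in \cite{ge-li-li} expands the Pfaffian into nonnegative terms, which requires a positive lower bound. The basic difficulty in Theorem \ref{thm:main} is that $L_k$ has no sign for $k\geq3$, even if $K>0$ \cite{geroch}.

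Our starting point is an idea of Ghomi \cite{ghomi}. He substitutes the Gauss equation of a convex hypersurface into the Chern-Gauss-Bonnet formula, and uses a nullity condition to eliminate the terms of higher order in the ambient curvature. What remains is affine in the curvature, with linear part
\be\label{eq:term}
\sum_{i<j}K_{ij}\prod_{\ell\neq i,j}\kappa_\ell,
\ee
which has a sign by convexity. To prove Theorem \ref{thm:main} we isolate this term without any nullity, by means of an identity for the minimum points of a family of convex functions. This bounds the integral of \eqref{eq:term} when $\kappa_\ell$ are the eigenvalues of the Hessian of \emph{any} Lipschitz convex function. Choosing that function by optimal transport, we find that the linear term controls all the higher order ones. The latter step is modeled on Serre's inequality for divergence-free tensors \cite{serre}, while the parametrization by minimum points is that of the barycenter method \cite{bcg,kleiner}. The use of distance functions as semiconvex coordinates goes back to Perelman \cite{perelman}.

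For Theorem \ref{thm:op} we keep all the terms produced by the Gauss equation, and use induction on the dimension of level sets in suitable annuli, as in \cite{petrunin}. Here a conformal change restores the lower curvature bound on each level set; cf. \cite{lytchak-stadler}, where such changes are used for upper bounds.

\section{The Gauss-Bonnet Integrands}\label{sec:forms}
We use the algebra of double forms \cite{kulkarni}. A \emph{double form} of degree $p$ on a Euclidean space $(V^n,g)$ is a bilinear form on $\Lambda^pV$. Products are given by
\[
(\alpha\otimes\beta)(\alpha'\otimes\beta'):=(\alpha\wedge\alpha')\otimes(\beta\wedge\beta'),
\]
and are commutative. Symmetric bilinear forms on $V$ have degree $1$. The curvature tensor
\[
R(X,Y)Z:=\nabla_X\nabla_YZ-\nabla_Y\nabla_XZ-\nabla_{[X,Y]}Z
\]
defines the double form $R(X\wedge Y,Z\wedge W):=\langle R(X,Y)W,Z\rangle$ of degree $2$. For the unit sphere $R=g^2/2$. If $T$ has degree $n$, let $[T]:=T(e,e)$, where $e$ is a unit $n$-vector. We set
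\[
L_k:=[R^kg^{n-2k}],\qquad\text{and}\qquad S:=R+g^2/2.
\]
Then $L_k$ is a linear combination of the functions $[S^jg^{n-2j}]$ with $j\leq k$, and conversely. If $T$ has degree $p$, then $[Tg^{n-p}]$ is a multiple of the trace of $T$. Averaging over orthonormal bases gives
\be\label{eq:average}
[Tg^{n-p}]=n!\,(p!)^{-1}\int [T|_E]\,dE,
\ee
where $dE$ is the invariant probability measure on $p$-planes $E\subset V$.

We write $T\geq0$ if $T(\xi,\xi)\geq0$ for all decomposable $\xi$. So $K\geq-1$ means that $S\geq0$.

\begin{lemma}\label{lem:sign}
Let $a\geq b\geq0$ be symmetric bilinear forms. If $T\geq0$, then $Ta^j\geq Tb^j\geq0$. If $S$ has nonnegative curvature operator, then so does $S+ab$, and $S^j\geq0$ for all $j$.
\end{lemma}

\begin{proof}
Any nonnegative symmetric form is a sum of forms $\theta\otimes\theta$. The value of $T(\theta\otimes\theta)$ at $(\xi,\xi)$ is $T(\iota_\theta\xi,\iota_\theta\xi)$, and $\iota_\theta\xi$ is decomposable when $\xi$ is. This yields the first claim. Double forms which are sums of squares $\omega\otimes\omega$ are closed under sums and products, which yields the rest.
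\end{proof}

If $a$ has an orthonormal eigenbasis $e_i$ with eigenvalues $\lambda_i$, and $S_{ij}:=S(e_i\wedge e_j,e_i\wedge e_j)=K_{ij}+1$, then
\be\label{eq:affine}
[Sa^{n-2}]=(n-2)!\sum_{i<j}S_{ij}\prod_{\ell\neq i,j}\lambda_\ell,
\ee
which is an expression of the form \eqref{eq:term}. For a hypersurface $\Gamma$ with unit normal $\nu$ and second fundamental form $\II=\nabla\nu$, and for a conformal metric $g'=e^{2w}g$, we have
\be\label{eq:Gauss}
R_\Gamma=R|_\Gamma+\II^2/2,\qquad
R'=e^{2w}\Big(R-g\big(\nabla^2w-dw\otimes dw+\tfrac12|dw|^2g\big)\Big).
\ee

We also need to smooth distance functions. Suppose that $\phi$ is Lipschitz, and $\nabla^2\phi\geq-\lambda g$ in the support sense near a compact set. Riemannian convolution \cite{greene-wu} yields smooth functions $\phi_i$ which converge uniformly to $\phi$ near that set, and satisfy $\nabla^2\phi_i\geq-(\lambda+1)g$. By this uniform semiconvexity, if $x_i\to x$, then every limit of $\nabla\phi_i(x_i)$ is a subgradient of $\phi$ at $x$. When $K\geq-1$, Hessian comparison allows us to take $\phi=-d_q^2/2$, or $\phi=-d_Z$ away from a closed set $Z$, where $d$ denotes distance. The subgradients of $-d_q^2/2$ at $x$ are convex combinations of the \emph{minimizing vectors} from $x$ to $q$, that is, the vectors $X$ with $\exp_x(X)=q$ and $|X|=d(x,q)$. Those of $-d_Z$ are convex combinations of the unit initial vectors of shortest geodesics to $Z$.

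\section{The Affine Term}
Let $u,f_1,\dots,f_N$ be smooth functions on an open set $U\subset M$, and $w_\alpha$ be vector fields on $U$ such that
\be\label{eq:dual}
\sum_\alpha df_\alpha(X)\,w_\alpha=X
\ee
for all tangent vectors $X$. Let $c\mapsto x(c)\in U$ be a smooth map, defined on an open subset of $\R^N$. Assume that $x(c)$ is a critical point of $u+\sum c_\alpha f_\alpha$, and that the Hessian $B$ of this function at $x(c)$ is positive definite. Let $e_i$ be an orthonormal eigenbasis of $B$, with eigenvalues $\lambda_i$, and set
\[
\Theta(X,Y):=\sum_\alpha\nabla^2f_\alpha(X,Y)\,w_\alpha,\qquad \tau:=\sum_i\frac{\Theta(e_i,e_i)}{\lambda_i}.
\]
We regard these as functions of $c$, and write $\partial_\alpha:=\partial/\partial c_\alpha$.

\begin{lemma}\label{lem:identity}
We have
\[
2\sum_{i<j}\frac{K_{ij}}{\lambda_i\lambda_j}
=-\sum_{\alpha,\beta}\partial_\alpha\partial_\beta\langle w_\alpha,w_\beta\rangle
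+2\sum_\alpha\partial_\alpha\langle w_\alpha,\tau\rangle
-|\tau|^2+\sum_{i,j}\frac{|\Theta(e_i,e_j)|^2}{\lambda_i\lambda_j}.
\]
\end{lemma}

\begin{proof}
Differentiating the critical point equation, and then \eqref{eq:dual}, gives
\be\label{eq:dx}
\partial_\alpha x=-\sum_i\frac{df_\alpha(e_i)}{\lambda_i}e_i,\qquad
\sum_\alpha df_\alpha(Y)\nabla_Xw_\alpha=-\Theta(X,Y).
\ee
Let $D_\alpha$ be the covariant derivative along the map $x$ in the direction $\partial_\alpha$, and sum over repeated Greek indices. By \eqref{eq:dual} and \eqref{eq:dx},
\begin{gather*}
D_\alpha w_\alpha=\tau,\qquad
\langle D_\beta w_\alpha,D_\alpha w_\beta\rangle=\sum_{i,j}\frac{|\Theta(e_i,e_j)|^2}{\lambda_i\lambda_j},\\
\langle R(\partial_\alpha x,\partial_\beta x)w_\alpha,w_\beta\rangle=-2\sum_{i<j}\frac{K_{ij}}{\lambda_i\lambda_j}.
\end{gather*}
Since $\partial_\beta\langle w_\alpha,w_\beta\rangle=\langle D_\beta w_\alpha,w_\beta\rangle+\langle w_\alpha,\tau\rangle$, we have
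\[
\partial_\alpha\partial_\beta\langle w_\alpha,w_\beta\rangle
=\langle D_\alpha D_\beta w_\alpha,w_\beta\rangle+\langle D_\beta w_\alpha,D_\alpha w_\beta\rangle+\partial_\alpha\langle w_\alpha,\tau\rangle.
\]
It remains to substitute $D_\alpha D_\beta w_\alpha=D_\beta\tau+R(\partial_\alpha x,\partial_\beta x)w_\alpha$, and to note that $\langle D_\beta\tau,w_\beta\rangle=\partial_\beta\langle\tau,w_\beta\rangle-|\tau|^2$.
\end{proof}

A \emph{$\Lambda$-frame} on a ball $B_\rho(p)$, $\rho\leq1$, consists of $N\leq\Lambda$ smooth functions $f_\alpha$, which vanish at $p$ and satisfy
\be\label{eq:frame}
\nabla^2f_\alpha\geq g,\qquad|\nabla f_\alpha|\leq\Lambda,\qquad\max_\alpha df_\alpha(\xi)\geq1/\Lambda
\ee
for all unit vectors $\xi$ tangent to the ball.

\begin{proposition}\label{prop:affine}
Let $M$ be complete with $K\geq-1$, and suppose that $B_\rho(p)$ admits a $\Lambda$-frame. Set $\rho':=\rho/(8\Lambda^2)$. Then every smooth convex function $u$ on $B_\rho(p)$ with $|\nabla u|\leq m$ satisfies
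\[
\int_{B_{\rho'}(p)}[S(\nabla^2u)^{n-2}]\leq C(n,\Lambda,m).
\]
\end{proposition}

\begin{proof}
Applying \eqref{eq:frame} along geodesics from $p$ gives $\max f_\alpha\geq d_p/\Lambda$. Hence
\[
U:=\{x\in B_\rho(p)\mid\max f_\alpha(x)<\rho/(4\Lambda)\}
\]
lies in $B_{\rho/4}(p)$, and contains all shortest geodesics between its points. Let $\kappa$ be a smooth convex nondecreasing function on $(-\infty,\rho/(4\Lambda))$, which vanishes up to $\rho/(8\Lambda)$ and tends to infinity at the endpoint. Replace $u$ by $u+\sum\kappa(f_\alpha)$. Then $u$ is convex and proper on $U$, and is unchanged on $B_{\rho'}(p)$. So for each $c\in(0,\infty)^N$ the function $u+\sum c_\alpha f_\alpha$ has a unique critical point $x(c)\in U$. This point is nondegenerate, and hence depends smoothly on $c$.

The operator $G$ associated to $\sum df_\alpha\otimes df_\alpha$ has eigenvalues in $[\Lambda^{-2},\Lambda^3]$. So the fields $w_\alpha:=G^{-1}\nabla f_\alpha$ are bounded, and satisfy \eqref{eq:dual}. If all $c_\alpha\geq1/2$, then $0\leq\nabla^2f_\alpha\leq2B$. Consequently $\lambda_i\geq1/2$, and
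\[
|\Theta(e_i,e_j)|\leq C\sqrt{\lambda_i\lambda_j},\qquad|\tau|\leq C.
\]
Fix $C_0>1$. Multiply the identity of Lemma \ref{lem:identity} by a cutoff function $\psi(c)\geq0$, which is compactly supported in $(1/2,\infty)^N$ and equals $1$ on the cube $Q:=[1,C_0]^N$. Integrate by parts to move all derivatives to $\psi$. As $S_{ij}=K_{ij}+1\geq0$, we obtain
\[
\int_Q\sum_{i<j}\frac{S_{ij}}{\lambda_i\lambda_j}\,dc\leq C(n,\Lambda,C_0).
\]

By \eqref{eq:dx}, $c\mapsto x(c)$ is a submersion with Jacobian $\sqrt{\det G}/\det B$. Its fiber over $x$ is the intersection of the positive orthant with the affine $(N-n)$-plane
\[
\Pi_x:=\Big\{c\;\Big|\;\nabla u(x)+\sum c_\alpha\nabla f_\alpha(x)=0\Big\}.
\]
Thus the coarea formula and \eqref{eq:affine} give
\be\label{eq:coarea}
\int_{B_{\rho'}(p)}\int_{\Pi_x\cap Q}[SB^{n-2}]\leq C(n,\Lambda,C_0).
\ee
By \eqref{eq:frame}, the convex hull of the vectors $\nabla f_\alpha(x)$ contains the ball of radius $1/\Lambda$ about the origin. So for $x\in B_{\rho'}(p)$ we may write
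\[
-\nabla u-2\sum\nabla f_\alpha=\sum c'_\alpha\nabla f_\alpha,\qquad0\leq c_\alpha'\leq C(\Lambda,m).
\]
If $C_0:=C(\Lambda,m)+3$, then $\Pi_x\cap Q$ contains the unit ball of $\Pi_x$ centered at $(c'_\alpha+2)$. Since $B\geq\nabla^2u$, Lemma \ref{lem:sign} and \eqref{eq:coarea} complete the proof.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}
First we show that the volume condition produces frames.

\begin{lemma}\label{lem:span}
There is $\theta=\theta(n,\epsilon)\in(0,1)$ with the following property. Let $M^n$ be complete, with
\be\label{eq:local}
K\geq-\theta,\qquad\text{and}\qquad|B_1(p)|\geq\left(\tfrac12+\epsilon\right)|B^n|,
\ee
and let $Q$ be a $\theta$-dense subset of $B_1(p)$. Then for each $x\in B_\theta(p)$ and unit vector $\xi\in T_xM$, there is $q\in Q$ such that $\langle X,\xi\rangle>\theta$ for every minimizing vector $X$ from $x$ to $q$.
\end{lemma}

\begin{proof}
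Otherwise there are counterexamples $(M_i,p_i,Q_i,x_i,\xi_i)$ with $\theta_i\to0$. For each $q\in Q_i$ choose a minimizing vector $X_q$ with $\langle X_q,\xi_i\rangle\leq\theta_i$. Identify $(T_{x_i}M_i,\xi_i)$ isometrically with $(\R^n,e_n)$. By Toponogov's theorem,
\[
d(q,q')\leq|X_q-X_{q'}|+o(1),
\]
uniformly in $q,q'\in Q_i$. After passing to a subsequence, $(M_i,p_i)$ converges to a pointed Alexandrov space, and the sets $\{(X_q,q)\mid q\in Q_i\}$ converge as well. Their limit is the graph of a $1$-Lipschitz map from a subset of a closed half of $B^n$ onto the closed unit ball of the limit space. So that ball has $n$-dimensional Hausdorff measure at most $|B^n|/2$. This contradicts \eqref{eq:local}, since volume measures converge weakly under a lower curvature bound \cite[Thm. 10.8]{bgp}.
\end{proof}

\begin{lemma}\label{lem:frame}
If \eqref{eq:local} holds, then $B_\rho(p)$ admits a $\Lambda$-frame, where $\rho$ and $\Lambda$ depend only on $n$ and $\epsilon$.
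\end{lemma}

\begin{proof}
Let $Q$ be a maximal $\theta$-separated subset of $B_1(p)$. Its cardinality is bounded by the Bishop-Gromov inequality. Smooth the functions $-d_q^2/2$, $q\in Q$, as in Section \ref{sec:forms}, and subtract their values at $p$. By Lemma \ref{lem:span} and compactness, sufficiently close approximations $f_1,\dots,f_N$ satisfy
\[
N\leq\Lambda,\qquad\nabla^2f_\alpha\geq-\Lambda g,\qquad|\nabla f_\alpha|\leq\Lambda,\qquad\max_\alpha df_\alpha(\xi)\geq2/\Lambda
\]
on $B_{\theta/2}(p)$, for some $\Lambda=\Lambda(n,\epsilon)$. Set $h:=\sum(f_\alpha+\Lambda\rho)^2$. On $B_\rho(p)$ we have $0\leq f_\alpha+\Lambda\rho\leq2\Lambda\rho$. Therefore
\[
|\nabla h|\leq4\Lambda^3\rho,\qquad\nabla^2h\geq(8\Lambda^{-2}-4\Lambda^3\rho)\,g.
\]
So for small $\rho$, the functions $f_\alpha+\Lambda^2(\Lambda+1)(h-h(p))$ form a $2\Lambda$-frame.
\end{proof}

Next we pass from the affine term to those of higher order. For an algebraic curvature tensor $T\geq0$ on a Euclidean space of dimension $d\geq2$, define
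\[
F(T):=\Big(\inf\big\{[Ta^{d-2}]\;\big|\;a>0,\ \det a=1\big\}\Big)^{d/2}.
\]
Then $F$ is upper semicontinuous, and $F(A^*T)=(\det A)^2F(T)$ for invertible linear maps $A$. As an infimum of linear functions, $F^{2/d}$ is superadditive, and hence so is $F$. By homogeneity,
\be\label{eq:amgm}
[Ta^{d-2}]\geq F(T)^{2/d}(\det a)^{1-2/d}
\ee
for all $a\geq0$. Furthermore,
\be\label{eq:F}
|[T^{d/2}]|\leq C\,F(T)\quad\text{for even $d$},\qquad\text{and}\qquad t^{d/2}\leq C\,F(T),
\ee
where $t$ is the least sectional curvature of $T$, and $C=C(d)$. Indeed, $[Tg^{d-2}]$ is a positive multiple of the average sectional curvature of $T$. Since the sectional curvatures are nonnegative and determine $T$, we have $|T|\leq C[Tg^{d-2}]$. So $|[T^{d/2}]|\leq C[Tg^{d-2}]^{d/2}$. The left side is invariant under unimodular linear maps, so the factor $g^{d-2}$ may be replaced by $a^{d-2}$ whenever $a>0$ and $\det a=1$. This gives the first inequality. The second follows from \eqref{eq:affine} and the arithmetic-geometric mean inequality.

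\begin{lemma}\label{lem:transport}
Let $T\geq0$ be a continuous field of algebraic curvature tensors on $\R^n$, supported in the ball of radius $\Lambda$ about the origin. Suppose that
\[
\int_{\R^n}[T(\nabla^2b)^{n-2}]\leq C_0
\]
for all smooth convex functions $b$ with $|\nabla b|\leq n$. Then, for every subspace $P\subset\R^n$ of dimension $d\geq2$,
\[
\int_{\R^n}F(T|_P)\leq C(n,\Lambda,C_0).
\]
\end{lemma}

\begin{proof}
Use coordinates $(z,t)\in P\times P^\perp$, and fix $t^0\in P^\perp$. Let $b_0$ be a smooth convex $1$-Lipschitz function on $P$. Let $\beta_\delta$ be a smooth convex function on $\R$ with $\beta_\delta(s)=|s|$ for $|s|\geq\delta$, and set
\[
b:=b_0(z)+\sum_j\beta_\delta(t_j-t_j^0).
\]
By Lemma \ref{lem:sign}, all terms in the expansion of $[T(\nabla^2b)^{n-2}]$ are nonnegative. Keep only the one which contains every $\beta_\delta''$, and let $\delta\to0$. Writing $T_0(z):=T(z,t^0)|_P$, we get
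\be\label{eq:slice}
\int_P[T_0(\nabla^2b_0)^{d-2}]\leq C_0.
\ee
It suffices to bound $\mu:=\int_PF(T_0)$ independently of $t^0$. When $d=2$ this is \eqref{eq:slice}. So assume that $d>2$ and $\mu>0$.

By Brenier's theorem \cite{brenier}, there is a convex $1$-Lipschitz function $b_0$ on $P$ whose gradient pushes $\mu^{-1}F(T_0)\,dz$ forward to the uniform probability measure on $B^d$. By McCann's theorem \cite[Thm. 4.4]{mccann}, its Alexandrov Hessian satisfies
\[
\det\nabla^2b_0=|B^d|\,F(T_0)/\mu
\]
almost everywhere on $\{F(T_0)>0\}$. The Hessians of the mollifications of $b_0$ converge to $\nabla^2b_0$ almost everywhere. So \eqref{eq:slice} holds for $b_0$ by Fatou's lemma. Now \eqref{eq:amgm} gives $C_0\geq|B^d|^{1-2/d}\mu^{2/d}$, as desired.
\end{proof}

Combining these results yields the local estimate:

\begin{proposition}\label{prop:local}
There are positive constants $\rho_0$ and $C$, depending only on $n$ and $\epsilon$, such that if $M^n$ is complete and satisfies \eqref{eq:local}, then
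\[
\int_{B_{\rho_0}(p)}|L_k|\leq C\quad\text{for all $k$},\qquad\text{and}\qquad\int_{B_{\rho_0}(p)}(K_{\min}+1)^{n/2}\leq C.
\]
\end{proposition}

\begin{proof}
Take the frame of Lemma \ref{lem:frame}, let $\rho'$ be as in Proposition \ref{prop:affine}, and set $\rho_0:=\rho'/2$. For each set $I$ of $n$ indices, let $f_I:=(f_\alpha)_{\alpha\in I}$. By the Cauchy-Binet formula, $\sum_I(\det df_I)^2\geq\Lambda^{-2n}$. So there is $\delta=\delta(n,\Lambda)>0$ such that the sets
\[
U_I:=B_{\rho_0}(p)\cap\{|\det df_I|\geq2\delta\}
\]
cover $B_{\rho_0}(p)$. Choose a continuous function $0\leq\chi_I\leq1$, which equals $1$ on $U_I$ and has compact support in $B_{\rho'}(p)\cap\{|\det df_I|>\delta\}$. On this support $df_I$ and its inverse are uniformly bounded. Define a tensor field on $\R^n$ by
\[
T(y):=\sum_{f_I(x)=y}\chi_I(x)\,\big((d_xf_I)^{-1}\big)^*S_x.
\]
Since $f_I$ is a local diffeomorphism near the support of $\chi_I$, this sum is finite, and $T$ is continuous. Also $T\geq0$, and its support is uniformly bounded.

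Given a smooth convex function $b$ on $\R^n$ with $|\nabla b|\leq n$, set $u:=b\circ f_I+n\sum_{\alpha\in I}f_\alpha$. Then $|\nabla u|\leq C$, and
\[
\nabla^2u=f_I^*\nabla^2b+\sum_{\alpha\in I}(b_\alpha+n)\nabla^2f_\alpha\geq f_I^*\nabla^2b\geq0,
\]
where $b_\alpha$ are the partial derivatives of $b$. So, by the area formula, Lemma \ref{lem:sign}, and Proposition \ref{prop:affine}, $T$ satisfies the hypothesis of Lemma \ref{lem:transport}. That lemma, the superadditivity of $F$, and the area formula now give
\[
\int_{U_I}F\big(S|_{(df_I)^{-1}P}\big)\leq C
\]
for every $d$-plane $P\subset\R^n$. The map $(df_I)^{-1}$ changes the invariant measure on $d$-planes by a bounded factor. Thus averaging over $P$, and summing over $I$, gives
\[
\int_{B_{\rho_0}(p)}\int F(S|_E)\,dE\leq C,\qquad 2\leq d\leq n.
\]
Taking $d=2j$, and using \eqref{eq:average} and \eqref{eq:F}, we bound the integral of $|[S^jg^{n-2j}]|$ for every $j\geq1$. The case $j=0$ is Bishop's inequality. This gives the first estimate. The second follows from \eqref{eq:F} with $d=n$.
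\end{proof}

Now let $M$ be as in Theorem \ref{thm:main}, and set $s:=\min\{r,\sqrt\theta\}$. By the Bishop-Gromov inequality, $|B_s(p)|\geq(\frac12+\epsilon)|B^n|s^n$. So the metric $g/s^2$ satisfies \eqref{eq:local} at every point. Since $M$ is covered by at most $C(n,D,r,\epsilon)$ balls of radius $s\rho_0$, Proposition \ref{prop:local} completes the proof. Corollary \ref{cor:open} follows by applying the same proposition to the metrics $(\rho_0/r)^2g$.

\section{Proof of Theorem \ref{thm:op}}
In this section all constants depend only on $n$, unless indicated otherwise. We prove the following statement by induction on $n$. It implies Theorem \ref{thm:op}, because the integrands are nonnegative by Lemma \ref{lem:sign}.

\begin{proposition}\label{prop:op}
Let $M^n$ be a closed, possibly disconnected, manifold which is covered by $N$ unit balls. If $S$ has nonnegative curvature operator, then
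\[
\int_M[S^kg^{n-2k}]\leq C(n,N),\qquad0\leq2k\leq n.
\]
\end{proposition}

For $k=0$ this is Bishop's inequality. So let $n\geq2$, and assume that the proposition holds in dimension $n-1$.

Fix a small absolute constant $\epsilon_0>0$, which is specified below. A \emph{scale} is a number $r=2^{-j}$, $j\geq0$. The \emph{core} of a pair $(p,r)$ is the set $\{r\leq d_p\leq2r\}$. We call the pair \emph{good} if $Z:=\{d_p\geq8r\}$ is nonempty, and
\be\label{eq:good}
d_p+d_Z-8r\leq\epsilon_0r\qquad\text{on}\quad\{r/2\leq d_p\leq4r\}.
\ee
Otherwise it is \emph{bad}. The next lemma is a version of the annulus coverings in \cite{petrunin,li}. Its first step is Gromov's argument on critical points \cite{gromov}.

\begin{lemma}\label{lem:cover}
$M$ is covered by annuli $\{0.9\,r\leq d_p\leq2.1\,r\}$, with $(p,r)$ good, such that at most $CN$ of them have any given scale.
\end{lemma}

\begin{proof}
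First we show that, for each $p$, at most $N_0=N_0(n)$ scales give bad pairs with nonempty core. For at most three of these, $Z$ is empty. For each of the others choose a point which violates \eqref{eq:good}. Let $x,x'$ be such points, with scales $r\leq r'/16$. A shortest geodesic from $x$ to $x'$ meets $\{d_p=8r\}$. Hence
\[
d(p,x)+d(x,x')-d(p,x')\geq d_p(x)+d_Z(x)-8r>\epsilon_0r.
\]
Let $x''$ be the point at distance $d(p,x)$ from $p$ on a shortest geodesic to $x'$. The left side above is at most $d(x,x'')$, which by Toponogov's theorem is at most $Cr\angle xpx'$. So the directions from $p$ to $x$ and $x'$ are uniformly separated, and the claim follows.

Let $Y_r$ be the set of points which do not lie in the core of any good pair of scale $\geq r$. We claim that an $r$-separated set $X_0\subset Y_r$ of diameter at most $2$ has at most $C$ points. Pick $x_1\in X_0$. Every other point of $X_0$ lies in the core of a pair $(x_1,s)$ with $s\geq r$, and this pair must be bad. So, by the doubling property, there are a scale $s_1\geq r$ and a set $X_1\subset X_0$ in the core of $(x_1,s_1)$, with diameter less than $s_1/2$ and at least $(\#X_0-1)/C$ points. Repeat this with $X_1$ in place of $X_0$, and so on. We obtain points $x_j$ and scales $s_1>s_2>\dots\geq r$. If $x\in X_J$, then $x_j$ lies in the core of $(x,s_j)$ for all $j\leq J$. Since $x_j\in Y_r$, these $J$ pairs are all bad. Thus $J\leq N_0$, which proves the claim.

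It follows that $Y_r$ is covered by $CN$ balls of radius $r$. Set $Y_2:=M$. Then, for each scale $r$, the set $Y_{2r}\setminus Y_r$ is covered by $CN$ balls of radius $r/10$ centered in it. Each center lies in the core of a good pair of scale $r$, so the ball lies in the corresponding annulus. Finally, $Y_r$ is empty once $8r$ is less than the injectivity radius of $M$.
\end{proof}

Next we need a version of Chern's transgression \cite{chern} for $L_k$. Let $W$ be a compact region between two level sets of a smooth function $f$ without critical points on $W$, and set $\nu:=\nabla f/|\nabla f|$. By a \emph{monomial of weight} $2j+a$ we mean a function $[(R|_\Gamma)^j\,\II^a g^{n-1-2j-a}]$ on the level sets $\Gamma$.

\begin{lemma}\label{lem:transgression}
If $k\geq1$ and $m:=n-2k\geq1$, then there are universal linear combinations $P$ and $Q$ of monomials, of weights $2k-1$ and $2k$ respectively, such that
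\[
\Big|\int_WL_k\Big|\leq\int_{\partial W}|P|+\int_W|Q|.
\]
\end{lemma}

\begin{proof}
After passing to a double cover, we may assume that $W$ is oriented. Consider differential forms with values in the exterior algebra of $\nu^\perp$. Let $D$ be the covariant exterior derivative of the induced connection on $\nu^\perp$. Decompose the metric and the curvature tensor as
\[
g=\vartheta+\eta\otimes\nu,\qquad R=\Omega+\Omega'(1\otimes\nu),
\]
where $\eta:=\langle\nu,\cdot\rangle$, and $\vartheta$, $\Omega$, $\Omega'$ take values in $\Lambda(\nu^\perp)$. Set $\alpha:=\nabla\nu$. The structure equations give $D\alpha=\Omega'$ and $D\vartheta=\eta\wedge\alpha$. The curvature of $\nu^\perp$ is $\tilde\Omega:=\Omega+\alpha^2/2$, and $D\tilde\Omega=0$ by the Bianchi identity. Since $D(\alpha^{2j+1})=(2j+1)\Omega'\alpha^{2j}$, the form
\[
\Psi:=k\int_0^1\alpha\big(\tilde\Omega-s^2\alpha^2/2\big)^{k-1}ds
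\]
satisfies $D\Psi=k\,\Omega'\Omega^{k-1}$. Identify $\Lambda^{n-1}(\nu^\perp)$ and $\Lambda^nTW$ with $\R$. Then, with signs which depend only on $n$ and $k$,
\begin{align*}
R^kg^m&=\pm k\,\Omega'\Omega^{k-1}\vartheta^m\pm m\,\eta\wedge\Omega^k\vartheta^{m-1}\\
&=\pm d(\Psi\vartheta^m)+m\,\eta\wedge(\pm\Omega^k\pm\alpha\Psi)\vartheta^{m-1}.
\end{align*}
On a level set, $\vartheta$, $\alpha$, and $\Omega$ restrict to $g$, $\II$, and $R|_\Gamma$. So Stokes' theorem completes the proof.
\end{proof}

\begin{lemma}\label{lem:annulus}
If $(p,r)$ is good and $2k<n$, then the integral of $[S^kg^{n-2k}]$ over the annulus $\{0.9\,r\leq d_p\leq2.1\,r\}$ is at most $Cr^{n-2k}$.
\end{lemma}

\begin{proof}
For the metric $\hat g:=g/r^2$ we have $\hat S=S/r^2+(1-r^2)\hat g^2/2$. So by Lemma \ref{lem:sign} we may assume that $r=1$. We choose $\epsilon_0$ so small that, by \eqref{eq:good} and Toponogov's theorem, shortest geodesics to $p$ and to $Z$ meet at angles $\geq5\pi/6$ on $\{1/2\leq d_p\leq4\}$. Smoothing $-d_p$ and $-d_Z$ yields functions $f$ and $h$ on $\{0.6\leq d_p\leq3.9\}$ with $|f+d_p|\leq0.01$, $|h|\leq9$, and
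\be\label{eq:fh}
\nabla^2f,\nabla^2h\geq-Cg,\qquad|\nabla f|,|\nabla h|\leq2,\qquad\langle\nabla f,\nabla h\rangle\leq-1/2.
\ee
In particular $|\nabla f|\geq1/4$. The region $W:=\{-2.2\leq f\leq-0.8\}$ contains the given annulus, and is foliated by the closed hypersurfaces $\Gamma=\{f=t\}$.

First we compare intrinsic and extrinsic distances on $\Gamma$. By \eqref{eq:fh}, the flows of $-\nabla f$ and $-\nabla h$ stretch lengths by a bounded factor in bounded forward time. The first flow decreases $f$ at a definite rate, and the second increases it at a definite rate. Let $x,y\in\Gamma$ with $d(x,y)\leq\delta$, where $\delta$ is small. Move a shortest geodesic between them by the first flow for time $C\delta$, and attach the trajectories of $x$ and $y$. This gives a path of length at most $C\delta$ from $x$ to $y$ in $\{t-C\delta\leq f\leq t\}$. Project it into $\Gamma$ along the second flow. The hitting time is at most $C\delta$, and has bounded derivative by \eqref{eq:fh}. So $x$ and $y$ are joined by a path of length at most $C\delta$ in $\Gamma$. Thus, by the Bishop-Gromov inequality in $M$, $\Gamma$ is covered by $C(n,\delta)$ intrinsic balls of radius $C\delta$.

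Next we restore the lower curvature bound on $\Gamma$. By \eqref{eq:fh}, $A:=\II+C_1g\geq0$ for some constant $C_1$. Since $-2\leq\langle\nabla h,\nu\rangle\leq-1/4$, the intrinsic Hessian of $h$ satisfies
\[
\nabla_\Gamma^2h=\nabla^2h|_\Gamma-\langle\nabla h,\nu\rangle\II\geq A/4-Cg.
\]
By the Gauss equation,
\[
R_\Gamma=S|_\Gamma+A^2/2-C_1Ag+(C_1^2-1)g^2/2.
\]
Set $w:=-4(C_1+1)h$, and give $\Gamma$ the metric $g':=\lambda e^{2w}g$. If the constant $\lambda$ is large enough, then \eqref{eq:Gauss} gives
\[
S':=R'+(g')^2/2=\lambda e^{2w}\big(S|_\Gamma+A^2/2+gb\big),\qquad\text{where}\quad b\geq A+g.
\]
So $S'$ has nonnegative curvature operator, by Lemma \ref{lem:sign}. The metrics $g$ and $g'$ are uniformly equivalent, and hence $(\Gamma,g')$ is covered by $C$ unit balls. Since $2k\leq n-1$, the inductive hypothesis yields
\[
\int_\Gamma\big[\big(S|_\Gamma+A^2/2+gA+g^2\big)^kg^{n-1-2k}\big]\leq C.
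\]
Each term in the expansion of this integrand is nonnegative, and every function
\[
[(S|_\Gamma)^jA^ag^{n-1-2j-a}],\qquad2j+a\leq2k,
\]
occurs there with a positive coefficient. So all these functions are bounded in $L^1(\Gamma)$. Substituting $R=S-g^2/2$ and $\II=A-C_1g$, we conclude that all monomials of weight at most $2k$ are bounded in $L^1(\Gamma)$.

Now Lemma \ref{lem:transgression} and the coarea formula give $|\int_WL_j|\leq C$ for $1\leq j\leq k$. The same holds for $j=0$ by Bishop's inequality. Hence $\int_W[S^kg^{n-2k}]\leq C$. Since this integrand is nonnegative, the proof is complete.
\end{proof}

If $2k<n$, then Lemmas \ref{lem:cover} and \ref{lem:annulus} yield
\[
\int_M[S^kg^{n-2k}]\leq CN\sum_{j\geq0}2^{-j(n-2k)}\leq2CN.
\]
If $2k=n$, then $\int_ML_k$ is a fixed multiple of $\chi(M)$ by the Chern-Gauss-Bonnet theorem \cite{chern}. There are at most $N$ components of $M$, each of diameter at most $2N$. So $|\chi(M)|\leq C(n,N)$ by Gromov's theorem \cite{gromov}, which bounds the Betti numbers of a closed connected manifold with $K\geq-1$ in terms of its dimension and diameter. Finally, $[S^k]-L_k$ is a linear combination of the terms $[S^jg^{n-2j}]$ with $j<k$, whose integrals were just bounded. This proves Proposition \ref{prop:op}, and hence Theorem \ref{thm:op}.

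\section{Notes}
\begin{note}\label{note:half}
The constant $1/2$ was used only in Lemma \ref{lem:span}, where it cannot be lowered. Consider a two-dimensional cone of angle less than $\pi$, with its vertex smoothed. Near the vertex, all shortest geodesics to distant points are directed outward, so the conclusion of that lemma fails. We do not know how to replace Proposition \ref{prop:affine} near such edges. This is a limitation of the proof, and we know of no counterexample to Theorem \ref{thm:main} without \eqref{eq:half}.
\end{note}

\begin{note}
Theorem \ref{thm:main} extends to collapsed manifolds whose universal cover $\tilde M$ satisfies \eqref{eq:half}. In that case
\[
\int_M|L_k|\leq C(n,r,\epsilon)\,|M|.
\]
Indeed, Proposition \ref{prop:local} bounds the integral of $|L_k|$ over each ball of a fixed radius $\rho$ in $\tilde M$. Integrating that bound over the centers in a fundamental domain gives $\int_M|L_k(y)|\,|B_\rho(\tilde y)|\,dy\leq C|M|$, where $\tilde y$ is a lift of $y$. The volumes $|B_\rho(\tilde y)|$ are bounded below by the Bishop-Gromov inequality.
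\end{note}

\begin{note}
If $K\geq1$ and $|M|\geq(\frac12+\epsilon)|\S^n|$, then by the Bishop-Gromov inequality Proposition \ref{prop:local} applies, with $\epsilon/2$ in place of $\epsilon$, at a scale which depends only on $n$ and $\epsilon$. Hence
\[
\int_MK_{\min}^{n/2}\leq C(n,\epsilon).
\]
The exponent $n/2$ in that proposition and in Corollary \ref{cor:open} is optimal. To see this, replace the vertex of a nearly flat round convex cone in $\R^{n+1}$ by a smooth cap of size $\delta$. Then $K_{\min}$ is of order $\delta^{-2}$ on a set whose volume is of order $\delta^n$.
\end{note}

\end{document}
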